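\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\adh}{\operatorname{adh}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\DC}{\mathbf{DC}}
\newcommand{\cat}{{}^{\frown}}

\begin{document}

\title[Productively paracompact spaces]{Trees of atomic spaces and Telg\'arsky's conjecture on productively paracompact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that a paracompact space $X$ has a paracompact (equivalently, normal) product with every paracompact space if and only if the first player has a winning strategy in the game $G(\DC,X)$, as conjectured by Telg\'arsky.
\end{abstract}

\maketitle

\section{Introduction}

All spaces are Hausdorff, and the standard facts on paracompactness that we use can be found in \cite[Section 5.1]{Eng}. A space $X$ is \emph{productively paracompact} if $X\times Y$ is paracompact for every paracompact space $Y$. A \emph{$\DC$-set} of $X$ is the union of a discrete family of compact subsets of $X$. In the game $G(\DC,X)$ of R. Telg\'arsky \cite{Tel75}, we put $F_0=X$, and in round $n$ Player I picks a $\DC$-set $L_n\subset F_n$, to which Player II replies with a closed set $F_{n+1}\subset F_n\setminus L_n$. Player I wins if
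\begin{equation*}
\bigcap_{n<\omega}F_n=\emptyset .
\end{equation*}
The space $X$ is \emph{$\DC$-like} if Player I has a winning strategy.

The problem of characterizing productively paracompact spaces goes back to H. Tamano \cite{Tamano}; see \cite{Prz} for background. E. Michael \cite{Michael} showed that the space of irrationals is not productively paracompact. K. Morita \cite{Morita63} proved that a paracompact space is productively paracompact if it is a countable union of closed locally compact subspaces, and this condition is known to be necessary for metrizable spaces. Telg\'arsky added the paracompact $C$-scattered spaces \cite{Tel71}, and then unified these sufficient conditions.

\begin{theorem}\label{th:Tel}
\cite[Theorem 14.6]{Tel75} If $X$ is paracompact and $\DC$-like, then $X\times Y$ is paracompact for every paracompact space $Y$.
\end{theorem}

The converse is known as \emph{Telg\'arsky's conjecture} (\footnote{It should not be confused with his conjecture on $k$-tactics in the Banach--Mazur game.}). The closest earlier work is that of K. Alster \cite{Alster06}, \cite{Alster13} and of Alster and P. Szewczak \cite{AS}, who confirmed it for certain $\omega_1$-metrizable spaces and certain generalized ordered spaces. To our knowledge, the general case had not been decided in ZFC (\footnote{We recall an announcement by Alster of a positive answer under an additional set-theoretic axiom, but cannot give a reference for it. Nothing below depends on it.}).

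In this paper we prove the conjecture (Theorem \ref{th:main}). With each space $X$ we associate one paracompact space $T(X)$, and we show that if $X$ is paracompact and $X\times T(X)$ is normal, then $X$ is $\DC$-like.

The method comes from F. Mynard's treatment of the Kuratowski--Mr\'owka theorem and its relatives \cite[Theorem 1]{Myn}. Write $\mathcal A\#\mathcal B$, and say that the families $\mathcal A$ and $\mathcal B$ \emph{mesh}, if each member of one meets each member of the other. If $R\subset X\times Y$ is a relation, $RF$ is the image of a set $F\subset X$, and $R(\mathcal F)$ is the (possibly degenerate) filter generated by the images of the members of a filter $\mathcal F$. In \cite{Myn}, a filter is tested by making it the neighborhood filter of the distinguished point of an atomic space (\footnote{A space is \emph{atomic} if all its points, with at most one exception, are isolated.}) and by looking at a diagonal in the product. Information passes between the product and the factors through the equivalence
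\begin{equation}\label{eq:mesh}
\{R\}\#(\mathcal F\times\mathcal G)\Longleftrightarrow R(\mathcal F)\#\mathcal G .
\end{equation}
One atomic space cannot suffice for our problem, because its product with any paracompact space is paracompact. We therefore use a whole tree of them.

\section{A test space for normality of products}\label{sec:test}

In this section we construct $T(X)$ and translate the normality of $X\times T(X)$ into a statement on filters.

Fix a space $X$, and let $\mathcal C$ be the set of its closed subsets, with the discrete topology. Let $S=\mathcal C^{<\omega}$, and let $B=\mathcal C^{\omega}$ carry the product topology. We write $|s|$ for the length of $s\in S$, $s\cat t$ for concatenation, and $\sigma|n$ for the initial segment of length $n$ of a sequence $\sigma$. The sets $[s]=\{\sigma\in B:s\subset\sigma\}$ form a clopen base of $B$. Each $\sigma\in B$ generates a possibly degenerate countably based filter on $X$, whose adherence is $\adh\sigma=\bigcap_{n}\sigma(n)$. Put
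\begin{equation*}
D=\{\sigma\in B:\adh\sigma=\emptyset\},\qquad
I=\{(\sigma,b)\in B\times X:b\in\adh\sigma\}.
\end{equation*}
The coordinates of $i\in I$ are denoted by $\sigma_i$ and $b_i$. Let $\mathcal K$ be the family of closed subsets of $B$ that are disjoint from $D$. It is stable under finite unions and contains $\{\sigma_i\}$ for every $i\in I$. The complements of its members form a base of the filter $\mathcal D$ of neighborhoods of $D$ in $B$.

The underlying set of $T=T(X)$ is the disjoint union
\begin{equation*}
T=D\sqcup\{\infty_s:s\in S\}\sqcup\bigl(I\times(\omega+1)\bigr).
\end{equation*}
Each point $y\in T$ has a \emph{position} $p(y)\in S\cup B$, given by
\begin{equation*}
p(\sigma)=\sigma,\qquad p(\infty_s)=s,\qquad p(i,n)=\sigma_i|n\ \ (n<\omega),\qquad p(i,\omega)=\sigma_i .
\end{equation*}
For $s\in S$ let
\begin{equation*}
T_s=\{y\in T:s\subset p(y)\},\qquad A_s=\{y\in T:p(y)=s\}.
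\end{equation*}
Basic neighborhoods are defined as follows.

\begin{enumerate}
\item The points $(i,n)$ with $n<\omega$ are isolated.

\item The basic neighborhoods of $(i,\omega)$ are the sets $\{i\}\times[n,\omega]$, for $n<\omega$.

\item The basic neighborhoods of $\sigma\in D$ are the sets $T_{\sigma|n}$, for $n<\omega$.

\item The basic neighborhoods of $\infty_s$ are the sets
\begin{equation*}
V(s,K)=\{\infty_s\}\cup\{(i,|s|):i\in I,\ \sigma_i\in[s]\setminus K\},\qquad K\in\mathcal K .
\end{equation*}
\end{enumerate}

Each of these sets contains a basic neighborhood of each of its points. This needs checking only for $T_s$, which is a basic neighborhood of each point of $D\cap T_s$, contains $\{i\}\times[|s|,\omega]$ along with $(i,\omega)$, and contains $V(t,\emptyset)=A_t$ along with $\infty_t$. Hence we have defined a topology in which all basic neighborhoods are open.

Thus an open atomic subspace $A_s$ sits at every node $s$ of the tree $S$, and the filter defining it is a preimage of $\mathcal D$. Each convergent sequence $\{i\}\times(\omega+1)$ takes one isolated point from each atomic space along the branch $\sigma_i$ (\footnote{The subspace $D\cup(I\times\{\omega\})$ is modeled on the Michael line \cite{Michael}. The use of a countable power of a discrete space to index sequences of closed sets comes from Morita \cite{Morita64}.}).

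\begin{lemma}\label{lem:para}
The space $T$ is Hausdorff, and each of its open covers is refined by a partition into open sets. In particular, $T$ is paracompact.
\end{lemma}

\begin{proof}
The complement of $T_s$ is the union of the sets $T_t$ with $|t|=|s|$, $t\neq s$, and of the sets $A_t$ with $|t|<|s|$. Hence $T_s$ is clopen. If $p(y)\neq p(y')$, then some $T_s$ contains exactly one of $y$ and $y'$. Since $\sigma_i\notin D$ for all $i$, two distinct points with the same position either are of the form $(i,\omega)$ and $(i',\omega)$, or lie in the same $A_s$. In the first case their basic neighborhoods are disjoint. In the second case it is enough to note that the isolated point $(i,|s|)$ is not in $V(s,\{\sigma_i\})$. So $T$ is Hausdorff.

Let $\mathcal G$ be an open cover of $T$, and call a set \emph{small} if it is contained in a member of $\mathcal G$. The set $Q=\{s\in S:T_s\text{ is not small}\}$ is stable under initial segments. Let $M$ be the set of minimal elements of $S\setminus Q$, and let
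\begin{equation*}
K=\{\sigma\in B:\sigma|n\in Q\text{ for every }n<\omega\}.
\end{equation*}
The set $K$ is closed in $B$. It misses $D$, because each point of $D$ has a small basic neighborhood. Thus $K\in\mathcal K$. Consider the following small open sets:

\begin{enumerate}
\item[(i)] the set $T_s$, for each $s\in M$;

\item[(ii)] one small set $V(s,K_s)$ with $K\subset K_s\in\mathcal K$, for each $s\in Q$;

\item[(iii)] one small set $\{i\}\times[n_i,\omega]$, for each $i\in I$ with $\sigma_i\in K$.
\end{enumerate}

Two different sets of the same kind are disjoint. If $y$ lies in a set of kind (ii) or (iii), then all finite initial segments of $p(y)$ are in $Q$, so that $y$ lies in no set of kind (i). A set of kind (iii) misses every set of kind (ii), because $\sigma_i\in K\subset K_s$. Finally, these sets cover $D$, all the points $\infty_s$ and all the points $(i,\omega)$. The remaining points are isolated, and adding their singletons gives the required partition.
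\end{proof}

The role of the diagonal is played by
\begin{equation*}
\Delta=\{(b_i,(i,\omega)):i\in I\}\subset X\times T .
\end{equation*}

\begin{lemma}\label{lem:diag}
The set $\Delta$ is closed in $X\times T$.
\end{lemma}

\begin{proof}
Let $(x,y)\notin\Delta$. If $y\in A_s$, then the open set $X\times A_s$ misses $\Delta$. If $y=(i,\omega)$, then $x\neq b_i$, and $(X\setminus\{b_i\})\times(\{i\}\times[0,\omega])$ misses $\Delta$. If $y=\sigma\in D$, pick $n$ with $x\notin\sigma(n)$. Whenever $(i,\omega)\in T_{\sigma|(n+1)}$, we have $b_i\in\sigma_i(n)=\sigma(n)$. Hence $(X\setminus\sigma(n))\times T_{\sigma|(n+1)}$ misses $\Delta$.
\end{proof}

A function $\nu:I\rightarrow\omega$ determines relations $R_s\subset X\times B$, for $s\in S$, by
\begin{equation*}
R_s=\{(b,\sigma):(\sigma,b)\in I\text{ and }\sigma|\nu(\sigma,b)=s\}.
\end{equation*}
Let $\mathcal N(x)$ be the neighborhood filter of $x$. We say that $X$ has \emph{property $(\ast)$} if $\nu$ can be chosen so that $R_s(\mathcal N(x))$ does not mesh with $\mathcal D$, for any $s\in S$ and $x\in X$. Explicitly,
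\begin{equation}
\forall s\in S\ \ \forall x\in X\ \ \exists U\in\mathcal N(x)\ \ \exists K\in\mathcal K:\quad R_sU\subset K. \tag{$\ast$}
\end{equation}
The next proof amounts to an application of (\ref{eq:mesh}) in each product $X\times A_s$.

\begin{proposition}\label{pro:normal}
If $X\times T(X)$ is normal, then $X$ has property $(\ast)$.
\end{proposition}

\begin{proof}
Since $I\times(\omega+1)$ is open in $T$, the set $H=X\times(D\cup\{\infty_s:s\in S\})$ is closed, and it is disjoint from $\Delta$. By Lemma \ref{lem:diag} and normality, there is an open set $O\supset\Delta$ with $\cl O\cap H=\emptyset$. For each $i\in I$, the points $(b_i,(i,n))$ converge to a point of $\Delta$. So we can choose $\nu(i)<\omega$ such that
\begin{equation*}
(b_i,(i,\nu(i)))\in O .
\end{equation*}

Let $s\in S$ and $x\in X$. As $(x,\infty_s)\in H$, there are $U\in\mathcal N(x)$ and $K\in\mathcal K$ such that $U\times V(s,K)$ misses $O$. Let $(b,\sigma)\in R_s$ with $b\in U$, and put $i=(\sigma,b)$. Then $\sigma\in[s]$ and $\nu(i)=|s|$, so that $(b,(i,|s|))\in O$. Therefore $(i,|s|)\notin V(s,K)$, that is, $\sigma\in K$.
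\end{proof}

\section{Characterization of productively paracompact spaces}

It remains to turn property $(\ast)$ into a winning strategy. We first describe the sets that Player I will use.

\subsection{Compact sets attached to members of $\mathcal K$}

For $s\in S$ and $K\in\mathcal K$, let $E(s,K)$ be the set of points $x\in X$ such that
\begin{equation*}
[s\cat t]\cap K\neq\emptyset\quad\text{for every finite sequence }t\text{ of closed neighborhoods of }x .
\end{equation*}

\begin{lemma}\label{lem:compact}
If $X$ is paracompact, then $E(s,K)$ is compact.
\end{lemma}

\begin{proof}
A sequence $t$ witnessing that $x\notin E(s,K)$ does the same for every point that is interior to all terms of $t$. Hence $E(s,K)$ is closed. It is therefore paracompact, and it suffices to show that it is countably compact.

Otherwise, $E(s,K)$ contains distinct points $x_k$, $k<\omega$, that form a closed discrete subset of $X$. By collectionwise normality there is a discrete family of open sets $G_k\ni x_k$. The sets $C_n=\bigcup_{k\geq n}\cl G_k$ are closed and have empty intersection, so that
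\begin{equation*}
\sigma=s\cat(C_0,C_1,\dots)\in D .
\end{equation*}
For each $n$, the sets $C_0,\dots,C_n$ are closed neighborhoods of $x_n\in E(s,K)$. Thus $[s\cat(C_0,\dots,C_n)]$ meets $K$ for each $n$. Since $K$ is closed, $\sigma\in K$, which contradicts $K\cap D=\emptyset$.
\end{proof}

The following well-known observation allows Player I slightly larger moves.

\begin{lemma}\label{lem:moves}
Let $X$ be paracompact. If Player I has a winning strategy in the variant of $G(\DC,X)$ in which $L_n$ may be any closed locally compact subset of $F_n$, then $X$ is $\DC$-like.
\end{lemma}

\begin{proof}
A closed locally compact set $L\subset X$ is a topological sum of locally compact $\sigma$-compact spaces \cite[Theorem 5.1.27]{Eng}. Write each summand as a union of compact sets $C_n$ with $C_0=\emptyset$ and $C_n\subset\operatorname{int}_LC_{n+1}$. The compact sets $C_{n+1}\setminus\operatorname{int}_LC_n$ with $n$ even, taken over all summands, form a discrete family, and so do those with $n$ odd. Hence $L=L'\cup L''$ for two $\DC$-sets $L'$ and $L''$. Player I replaces the move $L$ by two moves: first $L'$, and then, after the reply $F'$, the set $L''\cap F'$. The next reply of Player II is a legal reply to $L$.
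\end{proof}

\begin{proposition}\label{pro:strategy}
Every paracompact space with property $(\ast)$ is $\DC$-like.
\end{proposition}

\begin{proof}
Fix $\nu$ as in $(\ast)$. We describe a strategy in the game of Lemma \ref{lem:moves}. At the beginning of round $k$, Player I will have a locally finite indexed family $(P_\lambda)_{\lambda\in\Lambda_k}$ of closed sets with union $F_k$, and for each $\lambda\in\Lambda_k$ a sequence $s_\lambda\in S$ and a set $K_\lambda\in\mathcal K$, such that:

\begin{enumerate}
\item[(a)] $|s_\lambda|\geq k$, and every term of $s_\lambda$ contains $P_\lambda$;

\item[(b)] $R_{s_\lambda|k}P_\lambda\subset K_\lambda$;

\item[(c)] if $k>0$, each $\mu\in\Lambda_k$ has a designated \emph{parent} $\lambda\in\Lambda_{k-1}$, for which
\begin{equation*}
P_\mu\subset P_\lambda,\qquad s_\lambda\subset s_\mu,\qquad [s_\mu]\cap K_\lambda=\emptyset .
\end{equation*}
\end{enumerate}

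For $k=0$, apply $(\ast)$ to the empty sequence. It gives an open cover of $X$ by sets $U$ for which $R_\emptyset U$ is contained in a member of $\mathcal K$. Let $(P_\lambda)_{\lambda\in\Lambda_0}$ be a locally finite closed refinement, let $s_\lambda=\emptyset$, and choose $K_\lambda$ as in (b).

In round $k$, Player I plays
\begin{equation*}
L_k=\bigcup_{\lambda\in\Lambda_k}\bigl(P_\lambda\cap E(s_\lambda,K_\lambda)\bigr).
\end{equation*}
By Lemma \ref{lem:compact}, this is a locally finite union of compact subsets of $F_k$, so it is closed and locally compact. Let $F_{k+1}$ be the reply of Player II.

Fix $\lambda\in\Lambda_k$ and $x\in P_\lambda\cap F_{k+1}$. Since $x\notin E(s_\lambda,K_\lambda)$, there is a finite sequence $t$ of closed neighborhoods of $x$ such that $s_{\lambda,x}=s_\lambda\cat t$ satisfies $[s_{\lambda,x}]\cap K_\lambda=\emptyset$. Appending the term $X$ if necessary, we may assume that $|s_{\lambda,x}|\geq k+1$. By $(\ast)$, there are an open neighborhood $U_{\lambda,x}$ of $x$, which we take inside every term of $t$, and a set $K_{\lambda,x}\in\mathcal K$ such that
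\begin{equation*}
R_{s_{\lambda,x}|(k+1)}U_{\lambda,x}\subset K_{\lambda,x}.
\end{equation*}
The closed set $P_\lambda\cap F_{k+1}$ is paracompact, hence it is the union of a locally finite family of closed sets $P_\mu$, each contained in some $U_{\lambda,x(\mu)}$. Declare $\lambda$ to be the parent of these indices $\mu$, and put $s_\mu=s_{\lambda,x(\mu)}$ and $K_\mu=K_{\lambda,x(\mu)}$. Let $\Lambda_{k+1}$ be the disjoint union, over $\lambda\in\Lambda_k$, of the index sets so obtained. The family $(P_\mu)_{\mu\in\Lambda_{k+1}}$ is locally finite because $(P_\lambda)_{\lambda\in\Lambda_k}$ is. Its union is $F_{k+1}$, and (a), (b) and (c) hold.

Suppose that, in a play following this strategy, there is a point $b\in\bigcap_kF_k$. For each $k$ the set $\{\lambda\in\Lambda_k:b\in P_\lambda\}$ is finite and nonempty, and it contains the parent of every $\mu\in\Lambda_{k+1}$ with $b\in P_\mu$. By K\"onig's lemma there are $\lambda_k\in\Lambda_k$ such that $b\in P_{\lambda_k}$ and $\lambda_k$ is the parent of $\lambda_{k+1}$, for all $k$. By (a) and (c), $\sigma=\bigcup_ks_{\lambda_k}$ is an element of $B$ and $b\in\adh\sigma$. Thus $(\sigma,b)\in I$.

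Let $k=\nu(\sigma,b)$. Then $(b,\sigma)\in R_{\sigma|k}$ and $\sigma|k=s_{\lambda_k}|k$, so that $\sigma\in K_{\lambda_k}$ by (b). But $\sigma\in[s_{\lambda_{k+1}}]$, and this set misses $K_{\lambda_k}$ by (c). This contradiction shows that the strategy is winning.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
The following are equivalent for a space $X$:

\begin{enumerate}
\item $X$ is paracompact and $\DC$-like;

\item $X\times Y$ is paracompact for every paracompact space $Y$;

\item $X\times Y$ is normal for every paracompact space $Y$;

\item $X$ is paracompact and $X\times T(X)$ is normal;

\item $X$ is paracompact and has property $(\ast)$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1\Longrightarrow2)$ is Theorem \ref{th:Tel}, and $(2\Longrightarrow3)$ holds because paracompact spaces are normal.

$(3\Longrightarrow4)$. Taking a singleton for $Y$, we see that $X$ is normal, hence Tychonoff. By Tamano's theorem \cite[Theorem 5.1.38]{Eng}, a Tychonoff space $X$ is paracompact if $X\times\beta X$ is normal. So $X$ is paracompact. The product $X\times T(X)$ is normal because $T(X)$ is paracompact by Lemma \ref{lem:para}.

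$(4\Longrightarrow5)$ is Proposition \ref{pro:normal}, and $(5\Longrightarrow1)$ is Proposition \ref{pro:strategy}.
\end{proof}

\section{Further applications}

Theorem \ref{th:main} turns results on paracompact $\DC$-like spaces into results on productively paracompact spaces. The manipulations of strategies in Corollaries \ref{cor:sum}, \ref{cor:Gdelta} and \ref{cor:closed} are of a standard kind (see \cite{Tel75}), and only the conclusions about products are claimed as new.

\subsection{Global properties}

For Lindel\"of spaces, property $(\ast)$ takes a form that mentions neither games nor products.

\begin{corollary}\label{cor:Lind}
Let $X$ be a regular Lindel\"of space, and let $\mathcal O$ be the set of its open subsets, with the discrete topology. The following are equivalent:

\begin{enumerate}
\item $X$ is productively paracompact;

\item the sequences of open sets that cover $X$ form a $G_\delta$-subset of $\mathcal O^\omega$.
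\end{enumerate}
\end{corollary}

\begin{proof}
Passing to complements, we see that (2) holds if and only if $B\setminus D$ is a countable union of members of $\mathcal K$.

$(1\Longrightarrow2)$. Let $\nu$ be as in $(\ast)$. As $X$ is Lindel\"of, for each $s\in S$ there are sets $K_{s,m}\in\mathcal K$, $m<\omega$, that cover $R_sX$. For $n,m<\omega$, the set $\bigcup_{|s|=n}([s]\cap K_{s,m})$ is the union of a discrete family of members of $\mathcal K$, so it belongs to $\mathcal K$. These countably many sets cover $B\setminus D$. Indeed, if $b\in\adh\sigma$ and $s=\sigma|\nu(\sigma,b)$, then $\sigma\in[s]\cap R_sX$.

$(2\Longrightarrow1)$. Let $B\setminus D=\bigcup_nK_n$ with $K_n\in\mathcal K$, and let $\nu(\sigma,b)$ be the least $n$ with $\sigma\in K_n$. Then $R_sX\subset K_{|s|}$ for every $s$, so that the paracompact space $X$ has property $(\ast)$.
\end{proof}

\begin{corollary}\label{cor:sum}
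A paracompact space that is the union of countably many closed productively paracompact subspaces is productively paracompact.
\end{corollary}

\begin{proof}
Let $X_m$, $m<\omega$, be the subspaces. By Theorem \ref{th:main} they are $\DC$-like. Split the rounds into infinite sets $N_m$, $m<\omega$. In the rounds $n\in N_m$, Player I follows a winning strategy for $X_m$, regarding the sets $F_n\cap X_m$, $n\in N_m$, as the successive positions. (The first move of that strategy is intersected with the current position.) Then $\bigcap_nF_n$ misses every $X_m$. So the whole space is $\DC$-like.
\end{proof}

H. Tanaka \cite{Tanaka} proved that $Z\times\prod_{n<\omega}X_n$ is paracompact whenever $Z$ is a perfect (\footnote{A space is \emph{perfect} if each of its closed subsets is a $G_\delta$-set.}) paracompact space and each $X_n$ is a paracompact $\DC$-like space. Together with Theorem \ref{th:main}, this gives:

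\begin{corollary}\label{cor:power}
If $Z$ is a perfect paracompact space and each $X_n$ is productively paracompact, then $Z\times\prod_{n<\omega}X_n$ is paracompact. In particular, the countable power of a productively paracompact space is paracompact.
\end{corollary}

\subsection{Local properties}

Morita's sufficient condition becomes necessary as soon as compact sets are $G_\delta$-sets. This extends the metrizable case to all perfect paracompact spaces, for instance to stratifiable spaces and to regular hereditarily Lindel\"of spaces.

\begin{corollary}\label{cor:Gdelta}
Let $X$ be a paracompact space in which every compact set is a $G_\delta$-set. The following are equivalent:

\begin{enumerate}
\item $X$ is productively paracompact;

\item $X$ is a countable union of closed locally compact subspaces.
\end{enumerate}
\end{corollary}

\begin{proof}
$(2\Longrightarrow1)$ is the theorem of Morita quoted in the Introduction.

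$(1\Longrightarrow2)$. By collectionwise normality, every $\DC$-set of $X$ is a $G_\delta$-set. Fix a winning strategy of Player I. We define partial plays indexed by $u\in\omega^{<\omega}$, ending in positions $F_u$, with $F_\emptyset=X$. Let $L_u$ be the move prescribed after the partial play $u$. Write $F_u\setminus L_u$ as a union of closed sets $F_{u\cat m}$, $m<\omega$, and use these as the replies of Player II. A point outside all the sets $L_u$ would belong to every position of some play following the strategy. Hence the countably many closed locally compact sets $L_u$ cover $X$.
\end{proof}

\subsection{Closed maps}

If $f$ is a closed map, then $f\times Id_Y$ need not be closed; it is closed for every $Y$ only when $f$ is perfect (see \cite[Section 2]{Myn}). So the following does not result directly from the invariance of paracompactness under closed maps.

\begin{corollary}\label{cor:closed}
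Let $f:X\rightarrow Z$ be a closed continuous surjection. If $X$ is productively paracompact, then so is $Z$.
\end{corollary}

\begin{proof}
The space $Z$ is paracompact \cite[Theorem 5.1.33]{Eng}. Let $L$ be the union of a discrete family $(C_\alpha)$ of compact subsets of $X$, and let $N$ be the set of points that belong to $f(C_\alpha)$ for infinitely many $\alpha$. If $z\notin N$, then
\begin{equation*}
Z\setminus f\Bigl(\bigcup\{C_\alpha:z\notin f(C_\alpha)\}\Bigr)
\end{equation*}
is a neighborhood of $z$ that meets only finitely many $f(C_\alpha)$. Hence every closed subset of $f(L)$ that misses $N$ is locally compact.

Each set $N\cap f(C_\beta)$ is finite. Otherwise we could pick distinct points $z_n$ in it, distinct indices $\alpha_n$, and points $x_n\in C_{\alpha_n}$ with $f(x_n)=z_n$. All subsets of $\{x_n:n<\omega\}$ are closed, so $\{z_n:n<\omega\}$ would be an infinite closed discrete subset of the compact set $f(C_\beta)$. It follows that, for every $N'\subset N$, the set $L\cap f^{-1}(N')$ has a closed trace on each $C_\beta$. It is therefore closed, and so is its image $N'$. Thus $N$ is closed and discrete.

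By Theorem \ref{th:main}, Player I has a winning strategy on $X$. In the game of Lemma \ref{lem:moves} on $Z$, Player I keeps an auxiliary play on $X$, whose position is $f^{-1}(F)$ when the position in $Z$ is $F$. If the strategy prescribes $L\subset f^{-1}(F)$, then Player I plays $N$ and, after the reply $F'$, plays $F'\cap f(L)$. The next reply $F''$ misses $f(L)$, so that $f^{-1}(F'')$ is a legal reply to $L$. The positions of the auxiliary play have empty intersection and $f$ is onto, so the positions in $Z$ have empty intersection too. Hence $Z$ is $\DC$-like, and Theorem \ref{th:Tel} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alster06} K. Alster, \emph{On the class of $\omega_1$-metrizable spaces whose product with every paracompact space is paracompact}, Topology Appl. \textbf{153} (2006).

\bibitem{Alster13} K. Alster, \emph{On paracompactness in Cartesian products and Telg\'arsky's game}, Houston J. Math. \textbf{39} (2013).

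\bibitem{AS} K. Alster and P. Szewczak, \emph{Productivity of paracompactness in the class of GO-spaces}, Topology Appl. \textbf{160} (2013).

\bibitem{Eng} R. Engelking, \emph{General Topology}, Heldermann Verlag, Berlin, 1989.

\bibitem{Michael} E. Michael, \emph{The product of a normal space and a metric space need not be normal}, Bull. Amer. Math. Soc. \textbf{69} (1963), 375--376.

\bibitem{Morita63} K. Morita, \emph{On the product of paracompact spaces}, Proc. Japan Acad. \textbf{39} (1963), 559--563.

\bibitem{Morita64} K. Morita, \emph{Products of normal spaces with metric spaces}, Math. Ann. \textbf{154} (1964), 365--382.

\bibitem{Myn} F. Mynard, \emph{Products of compact filters and applications to classical product theorems}, arXiv:1002.3122.

\bibitem{Prz} T. C. Przymusi\'nski, \emph{Products of normal spaces}, Handbook of Set-Theoretic Topology, North-Holland, Amsterdam, 1984, 781--826.

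\bibitem{Tamano} H. Tamano, \emph{On compactifications}, J. Math. Kyoto Univ. \textbf{1} (1962), 161--193.

\bibitem{Tanaka} H. Tanaka, \emph{A class of spaces whose countable product with a perfect paracompact space is paracompact}, Tsukuba J. Math. \textbf{16} (1992), 503--512.

\bibitem{Tel71} R. Telg\'arsky, \emph{$C$-scattered and paracompact spaces}, Fund. Math. \textbf{73} (1971), 59--74.

\bibitem{Tel75} R. Telg\'arsky, \emph{Spaces defined by topological games}, Fund. Math. \textbf{88} (1975), 193--223.

\end{thebibliography}

\end{document}
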